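# The exact minimax risk of factor estimation in high-dimensional time series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the model of Lam, Yao and Bathia, in which a few stationary factors are observed in white noise of unknown covariance, with dimension proportional to sample size. We find the exact asymptotic minimax risk for the loading space, and the sharp threshold below which no estimator beats a random guess. The result holds for any fixed number of factors, general factor dynamics and any well-conditioned noise covariance. One polynomial-time estimator, built from sample autocovariances, attains this risk without knowing the dynamics, the factor strengths or the noise covariance.

## 1. Introduction

Lam, Yao and Bathia [1] consider a $p$-dimensional series

$$y_t=Ax_t+\Sigma^{1/2}z_t,\qquad t=1,\dots,n,$$

where $x_t\in\mathbb R^r$ is a latent stationary process and $z_t$ is white noise. The goal is to estimate the projection $\Pi$ onto the column space of $A$. For a rank-$r$ projection $\hat\Pi$ we use the sum of squared sines of the principal angles,

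$$\operatorname{loss}(\hat\Pi)=r-\operatorname{tr}(\hat\Pi\Pi).$$

How weak can the factors be, and how well can they be estimated? If $p\asymp n$ and $\|\Sigma\|$ is bounded, principal component analysis (PCA) is consistent as soon as $\lambda_{\min}(A^TA)\to\infty$. Both questions are therefore decided by bounded loadings, the case we solve.

### 1.1 Previous results

*Rates.* For factors of strength $p^{1-\delta}$, the autocovariance eigenanalysis of [1] has rate $p^\delta n^{-1/2}$. Lam and Yao [2], and Qiao, Wang, Yao and Zhang [3] for a reweighted estimator, obtain $p^{\delta/2}n^{-1/2}$ under further assumptions on the noise. These bounds say nothing when $\delta=1$ and $p\asymp n$. Zhao and Chen [4] combine lagged and contemporaneous covariances under heteroskedastic noise.

*Thresholds for particular matrices.* The PCA transition is classical [5, 6, 7]. Li, Wang and Yao [8] found the transition for the singular values of the lag-one autocovariance, for spherical noise and independent factors.

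*Limits for all estimators.* Exact results are known for signals with independent coordinates in i.i.d. noise [9, 10]. For rotationally invariant noise, the available formulas are replica predictions [11, 12], with optimality proved within a class of iterative algorithms [13]. These works do not treat serially dependent factors.

To my knowledge, the optimal risk and threshold in the model of [1] were not known, even for one factor in spherical noise.

### 1.2 Assumptions

**(A1)** The number $r$ is fixed, $p/n\to\gamma\in(0,\infty)$, $cI\preceq\Sigma\preceq CI$ and $\|A\|\le C$. The spectral distribution of $\Sigma_y=\Sigma+AA^T$ converges to $\nu$. There is an $r\times r$ matrix measure $\alpha$ with $A^Tg(\Sigma_y)A\to\int g\,d\alpha$ for continuous $g$, and $\Theta:=\alpha(\mathbb R)\succ0$.

**(A2)** The factor is a fixed, centred, stationary ergodic process. It has a continuous positive definite spectral density $f$, and
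$$\rho(k)=\mathbb E x_{t+k}x_t^T=\int e^{ik\omega}f(\omega)\frac{d\omega}{2\pi},\qquad\rho(0)=I.$$
For a known $k_0$, $\sum_{k=1}^{k_0}\rho(k)\rho(k)^T\succ0$.

**(A3)** The entries of the $z_t$ are independent of $x$ and i.i.d. from a fixed sub-Gaussian law with mean 0 and variance 1.

The limits $\nu$ and $\alpha$ always exist along subsequences. The *Gaussian model* is the case where $x$ and $z$ are Gaussian.

### 1.3 The result

For $z\in\mathbb C^+$ let $m(z)$ be the unique solution in $\mathbb C^+$ of

$$z=-\frac1m+\gamma\int\frac{\ell}{1+\ell m}\,d\nu(\ell).\tag{1}$$

By [14, 15], $m$ is the Stieltjes transform of a compactly supported law $\mu$ on $[0,\infty)$, the limiting spectral distribution of the $n\times n$ noise Gram matrix divided by $n$. It extends continuously to $\mathbb R\setminus\{0\}$. The law $\mu$ has mass $(1-\gamma)_+$ at $0$ and density $\operatorname{Im}m/\pi$ on the open set $\mathcal B=\{\lambda>0:\operatorname{Im}m(\lambda)>0\}$.

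Define

$$\beta(\ell)=\gamma\int\frac{\ell'^2\,d\nu(\ell')}{|\ell-\ell'|^2},\qquad 
\lambda_\ell=\ell+\gamma\ell\int\frac{\ell'\,d\nu(\ell')}{\ell-\ell'},\qquad
Q_0=\int_{\beta<1}\frac{\ell(1-\beta(\ell))}{\lambda_\ell}\,d\alpha(\ell),$$

where $\lambda_\ell$ is used only when $\beta(\ell)\le1$. The integrand of $Q_0$ is the usual squared overlap of a PCA outlier.

Put $\phi_0=I-\int\ell^{-1}d\alpha=\lim(I+A^T\Sigma^{-1}A)^{-1}\succ0$. For $\lambda\in\mathcal B$ let $w(\lambda,\ell)=|1+\ell m(\lambda)|^{-2}$ and

$$\phi(\lambda)=\phi_0+\int\frac w\ell\,d\alpha,\qquad
\psi(\lambda)=\int\frac{w}{\sqrt\lambda}\,d\alpha,\qquad
\chi(\lambda)=\int\frac{\ell w}{\lambda}\,d\alpha .$$

At $\lambda=0$ set $(\phi,\psi,\chi)=(\phi_0,0,I)$. Let $(a,b)$ be the largest pair of positive semidefinite $r\times r$ matrices with

$$\int(f^{-1}+a)^{-1}\frac{d\omega}{2\pi}=\int(\phi^{-1}+b)^{-1}d\mu=(I+a+b)^{-1}.\tag{2}$$

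It exists by Lemma 2. The key quantity is

$$\boxed{\;Q=Q_0+\int\psi\,b\,(I+\phi b)^{-1}\psi\,d\mu\;}$$

Finally, let $\mathfrak s$ be the spectral radius of $\mathcal T\circ\mathcal S$ on symmetric matrices, where

$$\mathcal T(\Delta)=\sum_{k\ne0}\rho(k)\Delta\rho(k)^T,\qquad \mathcal S(\Delta)=\int(\phi-I)\Delta(\phi-I)\,d\mu .$$

If $\phi\notin L^2(\mu)$, insert the weight $\min(1,j\|\phi\|^{-2})$ in $\mathcal S$ and take the supremum of the spectral radii over $j$.

**Theorem.** *Assume (A1)–(A3).*

*(i) Lower bound. In the Gaussian model, replace $(A,\Sigma)$ by $(OA,O\Sigma O^T)$ with $O$ Haar orthogonal. Let $\hat\Pi$ be any projection of rank $o(n)$ computed from the data and from $A,\Sigma,f$. Then for all $v\in\mathbb R^r$,*
$$\limsup\mathbb E\|\hat\Pi OAv\|^2\le v^TQv.$$

*(ii) Adaptive upper bound. There is a polynomial-time estimator $\hat\Pi_*$, using only the data, $r$ and $k_0$, such that under every model satisfying (A1)–(A3),*
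$$\operatorname{loss}(\hat\Pi_*)\le r-\operatorname{tr}(\Theta^{-1}Q)+o_P(1).$$

*(iii) Threshold. $Q\neq0$ if and only if $Q_0\ne0$ or $\mathfrak s>1$.*

*In particular, in the Gaussian model,*
$$\lim_{n\to\infty}\ \inf_{\hat\Pi}\ \sup_{O}\ \mathbb E_{OA,\,O\Sigma O^T}\operatorname{loss}(\hat\Pi)=r-\operatorname{tr}(\Theta^{-1}Q).$$

A rotation-equivariant estimator, such as PCA or those of [1, 2, 3], has the same risk for all $O$. For such estimators the lower bound holds at every individual $(A,\Sigma,f)$.

**Corollary.** *Let $r=1$ and $\|A\|^2\to\theta$.*

*(a) $Q>0$ if and only if $Q_0>0$ or $\ \sum_{k\ne0}\rho(k)^2\cdot\int(\phi-1)^2d\mu>1$.*

*(b) If $\Sigma=I$, then $Q>0$ if and only if $\theta^2\sum_{k\in\mathbb Z}\rho(k)^2>\gamma$. In that case the optimal squared cosine $q=Q/\theta$ is the unique root in $(0,1)$ of*
$$\frac{\gamma}{1-q}=\theta^2\int\frac{f^2}{1+\theta qf}\frac{d\omega}{2\pi}.$$

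*(c) If $\Sigma_y=I$, so that the covariance carries no information, then $Q>0$ if and only if $\theta^2\sum_{k\ne0}\rho(k)^2>\gamma$.*

For example, take $\Sigma=I$, $p=n$ and an AR(1) factor with coefficient $\rho$.

| Method | Threshold for $\theta$ | $\rho=0.9$ | $\rho\to1$ |
|---|---|---|---|
| PCA outlier | $1$ | $1$ | $1$ |
| Lag-one outlier [8, Theorem 2.1] | $2/(1+\sqrt3\lvert\rho\rvert)$ | $0.78$ | $0.73$ |
| Optimal | $\sqrt{(1-\rho^2)/(1+\rho^2)}$ | $0.32$ | $0$ |

The number of factors is taken as known, as in [1]. Unlike [1], we take factors and noise to be independent. We give no convergence rate for $\hat\Pi_*$, which is not tuned for practical use.

### 1.4 Method

We integrate by parts in the posterior along rotations that mix only nearly equal singular values of the data. This shows that the posterior second moment inverts an explicit operator, up to a small trace-norm error. The loadings then split into a diffuse part, which no estimator can find, and a part lying in a subspace of small dimension, which sample splitting recovers. No analysis of outlying eigenvalues is needed.

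Several ingredients have known origins. The kernel $w$ is that of Ledoit and Péché [16]. Equation (2) has the form of free subordination, and the series in Lemma 7 is Haagerup's [17]. Using a small Gaussian component to equilibrate eigenvectors is in the spirit of [18].

Below, $\|\cdot\|$, $\|\cdot\|_F$ and $\|\cdot\|_1$ are the operator, Frobenius and trace norms.

## 2. The deterministic quantities

Write $\Phi=\begin{pmatrix}\phi&\psi\\ \psi&\chi\end{pmatrix}$. Put $\bar w=\int w\,d(\operatorname{tr}\alpha)$, with $w=0$ off $\mathcal B$.

**Lemma 1.** *(a) For $\ell>0$, the function $m/(1+\ell m)$ is the Stieltjes transform of the probability measure*
$$\mu_\ell=w(\cdot,\ell)\mu+(1-\beta(\ell))_+\delta_{\lambda_\ell}.$$
*If $\beta(\ell)<1$, then $\lambda_\ell\in(0,\infty)\setminus\mathcal B$.*

*(b) On $\mathcal B\cup\{0\}$ we have $cI\preceq\Phi\preceq C(1+\bar w)I$. On $\mathcal B$ we have $\psi\succ0$.*

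*Proof.* (a) The function $u=-1/m$ maps $\mathbb C^+$ to itself, is asymptotic to $z$ at infinity, and is negative on $(-\infty,0)$. Hence $m/(1+\ell m)=1/(\ell-u)$ is the Stieltjes transform of a probability measure $\mu_\ell$ on $(0,\infty)$. Near any $\lambda>0$ with $u(\lambda)\ne\ell$, its density is $w\operatorname{Im}m/\pi$.

Equation (1) reads $z=u+\gamma\int\ell'u(u-\ell')^{-1}d\nu$, so $\operatorname{Im}z=(1-\beta(u))\operatorname{Im}u$. Thus $u(\mathbb C^+)=\{u\in\mathbb C^+:\beta(u)<1\}$. By Fatou's lemma, $u(\lambda)=\ell$ forces $\beta(\ell)\le1$. If $\beta(\ell)\le 1$, then as $u\to\ell$ within $u(\mathbb C^+)$,

$$\frac{z-\lambda_\ell}{u-\ell}=1-\gamma\int\frac{\ell'^2\,d\nu(\ell')}{(u-\ell')(\ell-\ell')}\longrightarrow1-\beta(\ell),$$

because $\ell'/(u-\ell')$ is bounded in $L^2(\nu)$ and converges almost everywhere. So $u(\lambda)=\ell$ is possible only at $\lambda=\lambda_\ell$, and the mass there is then $1-\beta(\ell)$. If $\beta(\ell)<1$, then

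$$\lambda_\ell/\ell=1-\beta(\ell)+\gamma\ell\int\ell'(\ell-\ell')^{-2}d\nu>0,\tag{3}$$

and the path $u=\ell+iy$ shows that $u(\lambda_\ell)=\ell$. In particular $m(\lambda_\ell)$ is real.

(b) Let $\lambda\in\mathcal B$. Take imaginary parts in (1), and in (1) multiplied by $m$. This gives $|m|^{-2}=\gamma\int\ell^2w\,d\nu$ and $\lambda=\gamma\int\ell w\,d\nu$, so $\lambda|m|^2\asymp1$. Hence, for $\ell\in\operatorname{supp}\alpha$, we have $w\ge c\lambda$ always and $w\le C\lambda$ for small $\lambda$. This gives the upper bound and $\psi\succ0$. The quadratic form of $\Phi$ at $(x,y)$ is

$$x^T\phi_0x+\int\frac{\ell w}\lambda\Big(y+\frac{\sqrt\lambda}{\ell}x\Big)^Td\alpha\,\Big(y+\frac{\sqrt\lambda}{\ell}x\Big).$$

It is at least $c(|x|^2+|y|^2)$, since $\phi_0\succ0$ and $\Theta\succ0$. ∎

By Lemma 1(a), $\int\phi\,d\mu\preceq I$, with equality if $Q_0=0$.

For $g\in\{f,\phi\}$, let $\int$ denote integration against $d\omega/2\pi$ or $\mu$ respectively. For $a\succeq0$ put

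$$g_a=(g^{-1}+a)^{-1},\qquad G_g(a)=\int g_a,\qquad \Psi_g(a)=G_g(a)^{-1}-I-a,$$
$$u_{g,a}=g_aG_g(a)^{-1}-I,\qquad D_{g,a}(\Delta)=\int u_{g,a}^*\Delta\, u_{g,a}.$$

The integrals are real matrices because $f(-\omega)=\overline{f(\omega)}$. Completing the square gives

$$v^T(I+\Psi_g(a))v=\min_{\int u=0}\int\big[(v+u)^*g^{-1}(v+u)+u^*au\big],\tag{4}$$

with minimizer $u=u_{g,a}v$. So $\Psi_g$ is increasing and bounded, and $\Psi_g(0)\succeq0$. It is continuous by dominated convergence.

Let $D^{(j)}_{\phi,b}$ be $D_{\phi,b}$ with the weight $\min(1,j\|\phi\|^{-2})$ inserted. Let $\mathfrak s(a,b)$ be the supremum over $j$ of the spectral radius of $D_{f,a}D^{(j)}_{\phi,b}$. It is lower semicontinuous.

**Lemma 2.** *For $\delta\ge0$, the system*
$$b=\delta I+\Psi_f(a),\qquad a=\delta I+\Psi_\phi(b)$$
*has a largest positive semidefinite solution $(a_\delta,b_\delta)$. For $\delta>0$ we have $\mathfrak s(a_\delta,b_\delta)<1$, and $(a_\delta,b_\delta)\downarrow(a_0,b_0)$ as $\delta\downarrow0$. The pair $(a_0,b_0)$ is the only solution of (2) with $\mathfrak s(a,b)\le1$.*

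*Proof.* For $\delta=0$ the system is (2). Monotone iteration from $(CI,CI)$ gives the largest solution. It increases with $\delta$. Its limit as $\delta\downarrow0$ is a solution dominating $(a_0,b_0)$, hence equal to it.

Use the minimizer for $a$ in (4) at $0$. This gives $D_{g,a}(a)\preceq\Psi_g(a)-\Psi_g(0)\preceq\Psi_g(a)$. For $\delta>0$ it follows that $D_{f,a_\delta}D_{\phi,b_\delta}(b_\delta)\preceq b_\delta-\delta I$. Since the maps are positive, $\mathfrak s(a_\delta,b_\delta)<1$. By semicontinuity, $\mathfrak s(a_0,b_0)\le1$.

Let $(a,b)$ be another solution of (2). Then $\Delta=a_0-a$ and $\Delta'=b_0-b$ are positive semidefinite, and both are nonzero. Let $P$ project onto the range of $\Delta$. In (4) for $f$ at $a_0$, use $u=(I-\varepsilon P)u_{f,a}v$. The first variation of the functional at $a$ vanishes, and $P\preceq C\Delta$. So for small $\varepsilon$,

$$\Delta'=\Psi_f(a_0)-\Psi_f(a)\preceq\big((1-\varepsilon)^2+C\varepsilon^2\big)D_{f,a}(\Delta)\preceq(1-\varepsilon)D_{f,a}(\Delta).$$

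Similarly, using $u=u_{\phi,b}v$ gives $\Delta\preceq D_{\phi,b}(\Delta')$, where the right side may be an infinite quadratic form.

It follows that $\Delta\preceq(1+\varepsilon)D^{(j)}_{\phi,b}(\Delta')$ for large $j$. Indeed, the matrices $D^{(j)}_{\phi,b}(\Delta')$ have a common kernel, contained in $\ker\Delta$. On the unit sphere of its complement, the open sets where the inequality is strict increase and cover, so compactness applies.

Therefore $\Delta'\preceq(1-\varepsilon^2)D_{f,a}D^{(j)}_{\phi,b}(\Delta')$, and $\mathfrak s(a,b)>1$. ∎

**Proof of Theorem (iii).** If $Q_0\ne0$ then $Q\neq0$. Otherwise $(0,0)$ solves (2) and $\mathfrak s(0,0)=\mathfrak s$. Since $\psi\succ0$ on $\mathcal B$, we have $Q\ne0$ exactly when $(0,0)$ is not the largest solution. By Lemma 2 this means $\mathfrak s>1$. ∎

Let $Q(\gamma',s)$ denote $Q$ for the model with ratio $\gamma'$ and noise covariance $\Sigma+sI$. In that model $\nu$ and $\alpha$ are translated by $s$.

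**Lemma 3.** *$Q(\gamma',s)\to Q$ as $(\gamma',s)\to(\gamma,0)$.*

*Proof.* Denote perturbed objects by primes. Fix $\lambda\in\mathcal B$ and a small disc in $\mathbb C^+$ around $m(\lambda)$. By Rouché's theorem, the perturbed equation (1) at $z=\lambda+iy$ has a root in this disc when the perturbation and $y>0$ are small. By uniqueness that root is $m'(z)$. Thus $m'\to m$ and $\Phi'\to\Phi$ pointwise on $\mathcal B$. Also $\Phi'(0)\to\Phi(0)$.

By Lemma 1(a), the total mass of $\bar w\mu$ is $\int\min(1,\beta)\,d(\operatorname{tr}\alpha)$. This is continuous in the parameters, since translation does not change $\ell-\ell'$. Scheffé's lemma gives $(1+\bar w')\mu'\to(1+\bar w)\mu$ in total variation.

The constants in Lemma 1(b) are locally uniform. Hence $\int h(\Phi',b')\,d\mu'\to\int h(\Phi,b)\,d\mu$ whenever $b'\to b$ and $h$ is continuous with at most linear growth in $\Phi$.

It follows that any limit point of the bounded family of largest perturbed solutions solves (2) and has $\mathfrak s(a,b)\le1$. By Lemma 2 it is $(a_0,b_0)$. The integral in $Q$ converges because $0\preceq\psi b(I+\phi b)^{-1}\psi\preceq\psi\phi^{-1}\psi\preceq\chi$. Finally, by (3) the integrand of $Q_0$ lies in $[0,1]$ and is continuous in the parameters. ∎

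**Proof of the Corollary.** Part (a) is Theorem (iii). In (c) we have $Q_0=0$ and $w=\lambda/\gamma$, so $\int(\phi-1)^2d\mu=\theta^2/\gamma$.

For (b), put $\ell=1+\theta$ and $\kappa=\theta/(\theta+\gamma)$. Then $\beta(\ell)=\gamma/\theta^2$ and $\lambda_\ell=\ell/\kappa$. The quadratic equation (1) gives
$$\phi=(\ell-\kappa\lambda)^{-1},\qquad\psi=\kappa\sqrt\lambda\,\phi,\qquad w=\kappa\lambda\phi/\theta.$$
If $\theta^2>\gamma$ then $Q_0>0$. Otherwise $m(\lambda_\ell)=-\kappa$, and differentiating (1) gives $\int\phi^2d\mu=(1-\theta^2/\gamma)^{-1}$. The threshold follows from (a).

Let $G$ be the common value in (2). Then $m((\ell+b)/\kappa)=-\kappa G$, so (1) gives $a=\kappa\theta(1-G)/(1-\kappa G)$. By Lemma 1(a),

$$Q=\kappa\theta-\kappa^2\int\lambda\phi_b\,d\mu=\kappa\theta-\frac{\kappa^2\gamma G}{1-\kappa G}=a.$$

Substituting $1-G=\int af^2/(1+af)$ gives the equation for $q$. Its left side increases in $q$ and its right side decreases. ∎

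## 3. An identity for the posterior

In Sections 3 and 4 the model is Gaussian and Haar rotated, and $\gamma\ne1$ until the proof of (i). We write $A=OA_*$ for the rotated loadings. The $p\times n$ data matrix is

$$Y=AX^T+O\Sigma^{1/2}Z,\qquad X\in\mathbb R^{n\times r}.$$

Let $M=Y^TY/n$ and write $Y=\sqrt n\,UM^{1/2}$, where $U^TU=I-P_0$ and $P_0$ projects onto $\ker Y$. With an independent standard Gaussian $Z_0\in\mathbb R^{n\times r}$, put

$$\Xi=\big(X,\ \sqrt n\,U^TA+P_0Z_0\big)\in\mathbb R^{n\times2r}.$$

The term $P_0Z_0$ only fills coordinates that would otherwise be zero. All moments of $\|\Xi\|_F/\sqrt n$ and $\|M\|$ are bounded, which gives the uniform integrability used below.

**Lemma 4.** *With probability tending to one, the spectrum of $M$ lies in a fixed set $\mathbb S=\{0\}\cup[c,C]$. For continuous $g$,*
$$n^{-1}\Xi^Tg(M)\Xi\to\int g\,d\sigma\quad\text{in probability},\qquad\sigma=\Phi\mu+\sigma_0.$$
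*Here $\sigma_0\succeq0$ is carried by $(0,\infty)\setminus\mathcal B$, and its lower right block has total mass $Q_0$.*

*Proof.* The noise is invariant under right rotations. So, given $X$, the laws in question depend only on $X^TX=nI+o_P(n)$. We may therefore assume $X=X_0+o_P(\sqrt n)$ with $X_0$ standard Gaussian.

With $X_0$ in place of $X$, the columns of $Y$ are i.i.d. $N(0,\Sigma_y)$ given $O$, where $\Sigma_y$ is now also rotated. The $\min(p,n)$ singular values of $Y/\sqrt n$ are then bounded above and below, as $\gamma\neq1$. Hence the replacement changes $M$, $U$ and $P_0$ by $o_P(1)$ in norm, and we may take $X=X_0$.

Gaussian regression gives $X=Y^T\Sigma_y^{-1}A+X'$. Here $X'$ is independent of $Y$ and has i.i.d. Gaussian rows with covariance tending to $\phi_0$. The terms $X'$ and $P_0Z_0$ contribute $\phi_0\mu$ and $\mu\{0\}I\,\delta_0$ to the two diagonal blocks, and their cross terms vanish.

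For the rest we use the anisotropic Marchenko–Pastur law [19, 20]: for bounded deterministic $u,v$ and $z\in\mathbb C^+$,

$$u^T\big[(YY^T/n-z)^{-1}+z^{-1}(I+m\Sigma_y)^{-1}\big]v\to0 .$$

By Lemma 1(a), this says that a population eigenvalue $\ell$ is spread over $\lambda>0$ according to $(\ell/\lambda)\mu_\ell(d\lambda)$. Since $Y^T=\sqrt nM^{1/2}U^T$, the remaining part of $\sigma$ is

$$\int\begin{pmatrix}1/\ell&\lambda^{-1/2}\\ \lambda^{-1/2}&\ell/\lambda\end{pmatrix}\otimes\alpha(d\ell)\ \mu_\ell(d\lambda).$$

Now insert the decomposition of $\mu_\ell$. ∎

Let $k(Y|X,A)$ be the conditional density of $Y$. It is a mixture of Gaussians over $\{O:OA_*=A\}$, and for orthogonal $R,R'$,

$$k(R'YR^T\,|\,RX,R'A)=k(Y|X,A).\tag{5}$$

The *symmetrized model* replaces $X$ by $RX$, with $R$ Haar and independent. Its marginal density $\bar k(Y)$ is invariant under rotations on both sides. Put

$$\mathcal G=\nabla_Y\log\big(k(Y|X,A)/\bar k(Y)\big).$$

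Call a sequence of models *regular* if $\mathbb E\|\mathcal G\|_F^2=O(n)$.

**Lemma 5.** *Fix any subsequence. For almost every $s$ near $0$, the models with noise covariance $\Sigma+sI$ are regular along a further subsequence.*

*Proof.* By (5), $\mathcal J(s)=\mathbb E\|\mathcal G\|_F^2$ is unchanged by symmetrization. In the symmetrized model let $\mathcal I(s)$ be the mutual information between $(X,A)$ and $Y$. Increasing $s$ adds independent Gaussian noise, so de Bruijn's identity gives

$$-2\mathcal I'(s)=\mathbb E\|\nabla\log k\|_F^2-\mathbb E\|\nabla\log\bar k\|_F^2=\mathcal J(s).$$

Two possible values $A,A'$ differ by an orthogonal $R'$ with $\operatorname{rank}(R'-I)\le2r$. Couple the corresponding mixtures by $O'=R'O$. The coupled $p\times p$ covariances are well conditioned and differ by a matrix of rank at most $4r$. By joint convexity of relative entropy,

$$\mathrm{KL}\big(k(\cdot|X,A)\,\|\,k(\cdot|X',A')\big)\le C(n+\|X\|_F^2+\|X'\|_F^2).$$

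Hence $\mathcal I(s_0)\le Cn$ for a small fixed $s_0<0$, and $\int_{s_0}^\infty\mathcal J\,ds\le2Cn$. By Fatou's lemma, $\liminf\mathcal J(s)/n<\infty$ for almost every $s>s_0$. ∎

We now work with operators on $\mathbb R^{n\times2r}=\mathbb R^n\otimes\mathbb R^{2r}$. Let

$$\mathcal C=\mathbb E\big[\operatorname{vec}\Xi\,(\operatorname{vec}\Xi)^T\mid Y\big].$$

For a matrix-valued function $\Lambda$, let $\Lambda(M)=\sum_ie_ie_i^T\otimes\Lambda(\lambda_i)$, summed over the eigenpairs of $M$.

Let $J$ be the cyclic shift on $\mathbb R^n$ and $f^{-1}(J)$ the block circulant with symbol $f^{-1}$. Let $T$ be the block Toeplitz covariance of $X$. Both $T$ and $f(J)$ have spectra bounded above and below. Approximating $f$ uniformly by trigonometric polynomials therefore gives $\|T^{-1}-f^{-1}(J)\|_F^2=o(n)$.

**Proposition 6.** *Assume regularity and let $\eta>0$. There are a continuous $g:[0,\infty)\to[0,1]$ and a continuous symmetric-matrix function $\Lambda$, bounded independently of $\eta$, with*
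$$\Lambda(0)=\Phi(0)^{-1},\qquad\int\big(1-g+\|\Lambda-\Phi^{-1}\|\big)d\mu\le\eta,$$
*such that $K=g(M)\big[\Lambda(M)+(f^{-1}(J)-I)\oplus0\big]$ satisfies*
$$\limsup n^{-1}\mathbb E\|K\mathcal C-g(M)\|_1\le\eta .$$

*Proof.* **Step 1: blocks.** Let $I_0=\{0\}$ and $I_j=((j-1)^2h^2,j^2h^2]$ for $1\le j\le C/h$. Choose a small $h$ such that no positive endpoint is an atom of $\sigma$. Let $P_j=1_{I_j}(M)$.

Call $j$ *good* if $\mu(I_j)\ge h^{3/2}$. The other blocks have total $\mu$-mass $O(h^{1/2})$. Sums below run over good $j$. Put

$$P=\sum P_j,\qquad c_j=(n\sigma(I_j))^{-1},\qquad\Lambda_h=\sum\mu(I_j)\sigma(I_j)^{-1}1_{I_j}.$$

Since $\sigma(I_j)\succeq c\mu(I_j)I$, the function $\Lambda_h$ is uniformly bounded. Since $\Phi$ is continuous on the open set $\mathcal B$, we have $\Lambda_h\to\Phi^{-1}$ in $L^1(\mu)$ as $h\to0$.

**Step 2: rotations.** Condition on $Y$. Take as reference measure the standard Gaussian law for $X$ and $Z_0$ and the prior for $A$. The posterior density is then proportional to

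$$\exp\big(-\tfrac12\langle X,(T^{-1}-I)X\rangle\big)\,k(Y|X,A).$$

Let $\Omega$ be a skew matrix with $\Omega=\sum P_j\Omega P_j$, and put $\Omega'=U\Omega U^T$. The flow
$$(X,A,Z_0)\mapsto(e^{u\Omega}X,\ e^{u\Omega'}A,\ e^{u\Omega}Z_0)$$
preserves the reference measure and sends $\Xi$ to $e^{u\Omega}\Xi$. Put $\mathcal N=(T^{-1}-I)\oplus0$. By (5) and the invariance of $\bar k$, the derivative of the log density along the flow is

$$-\langle\mathcal N\Xi,\Omega\Xi\rangle+\langle\mathcal G,Y\Omega-\Omega'Y\rangle .$$

Within a block the eigenvalues of $M^{1/2}$ differ by at most $h$. Therefore

$$\|Y\Omega-\Omega'Y\|_F=\sqrt n\,\|U[M^{1/2},\Omega]\|_F\le h\sqrt n\,\|\Omega\|_F .$$

**Step 3: integration by parts.** Let $B$ be any $Y$-measurable operator with $\|B\|\le1$. All error terms below are uniform in $B$. Take

$$\Omega(\Xi)=\sum P_j\big[(B\Xi)c_j\Xi^T-\Xi c_j(B\Xi)^T\big]P_j,\qquad V(\Xi)=\Omega(\Xi)\,\Xi .$$

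Expand $\Omega(\Xi)$ in a basis of block-diagonal skew matrices and integrate each coefficient by parts along its flow. Linear skew fields have zero divergence, so the derivatives of the coefficients add up to the Euclidean divergence of $V$. This gives

$$\big|\mathbb E\operatorname{div}V-\mathbb E\langle\mathcal N\Xi,V\rangle\big|\le h\sqrt n\,\big(\mathbb E\|\mathcal G\|_F^2\ \mathbb E\|\Omega\|_F^2\big)^{1/2}.$$

By Lemma 4, $n\|P_j\Xi c_j\|^2\to\|\sigma(I_j)^{-1}\|\le Ch^{-3/2}$. Also $\sum\|P_jB\Xi\|_F^2\le\|\Xi\|_F^2$. Thus $\mathbb E\|\Omega\|_F^2\le Ch^{-3/2}+o(1)$. By regularity, the right side above is at most $Ch^{1/4}n+o(n)$.

**Step 4: the two terms.** We have

$$V=\sum\big[P_j(B\Xi)\,c_j\Xi^TP_j\Xi-P_j\Xi\,c_j(B\Xi)^TP_j\Xi\big],\qquad c_j\Xi^TP_j\Xi\to I .$$

In each product, differentiating the second or third occurrence of $\Xi$ gives a linear map of rank at most $4r^2$ and norm $O_P(1)$. Differentiating the first occurrences therefore gives

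$$\operatorname{div}V=\operatorname{Tr}(PB)-\langle\Lambda_h(M)\Xi,B\Xi\rangle+o_P(n).$$

Next let $W=(T^{-1}-I)X\in\mathbb R^{n\times r}$. The entries of $X^TW$ are Gaussian quadratic forms. They have mean zero because $\rho(0)=I$, so they are $O_P(\sqrt n)$. Hence the component of $W$ in the column space of $X$ is $O_P(1)$.

Given $X$, the law of $P_j\Xi$ is invariant under rotations fixing that column space. So its inner products with the other component of $W$ are $O_P(\sqrt n)$. Thus $\Xi^TP_jW=O_P(\sqrt n)$, and

$$\langle\mathcal N\Xi,V\rangle=\langle P\mathcal N\Xi,B\Xi\rangle+o_P(n).$$

Substitute these two expressions in Step 3 and optimize over $B$. By trace-norm duality,

$$\limsup n^{-1}\mathbb E\big\|P(\Lambda_h(M)+\mathcal N)\,\mathcal C-P\big\|_1\le Ch^{1/4}.\tag{6}$$

**Step 5: smoothing.** Multiply the operator in (6) on the left by $g(M)$. Here $g$ is continuous, vanishes on the part of $\mathbb S$ outside the good blocks, and equals one on all but a small $\mu$-mass of the good blocks.

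Choose a continuous $\Lambda$ with $\Lambda(0)=\Phi(0)^{-1}$ that agrees with $\Lambda_h$ on the good blocks in $\mathbb S$, except near their positive endpoints. For any $Y$-measurable operator $E$,
$$\|E\mathcal C\|_1\le\mathbb E\big[\|E\Xi\|_F\|\Xi\|_F\mid Y\big].$$
By Lemma 4, replacing $\Lambda_h$ by $\Lambda$ therefore costs an arbitrarily small multiple of $n$. Replacing $T^{-1}$ by $f^{-1}(J)$ costs $o(n)$. ∎

## 4. Splitting the loadings, and the lower bound

The matrix $M$ is a bounded-rank perturbation of an orthogonally invariant matrix. Such a matrix is asymptotically free from deterministic matrices [21]. So normalized traces of polynomials in $M$ and $J^{\pm1}$ converge in probability to the trace $\tau$ of the free product $L^\infty(\mu)*L^\infty(d\omega/2\pi)$.

In the $2r\times2r$ matrices over this algebra, define the bounded self-adjoint element

$$\mathcal H=\Phi^{-1}+(f^{-1}-I)\oplus0 .$$

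Let $\mathbb E_\mu$ be the entrywise conditional expectation onto $L^\infty(\mu)$. Unbounded functions are treated as affiliated operators, which form a $*$-algebra because the trace is finite.

**Lemma 7.** *If $\mathcal H\succeq0$, then $\mathcal H$ is injective and $\mathcal H^{-1}$ is integrable. The lower right block of $\mathbb E_\mu\mathcal H^{-1}$ is $\chi-\psi b_0(I+\phi b_0)^{-1}\psi$.*

*Proof.* Put
$$H=f^{-1}+\phi^{-1}-I,\qquad\chi_0=\chi-\psi\phi^{-1}\psi,\qquad S=\begin{pmatrix}I&0\\ \psi\phi^{-1}&I\end{pmatrix}.$$
Then $S^T\mathcal HS=H\oplus\chi_0^{-1}$, so $H\succeq0$.

Fix $\delta>0$ and let $(a,b)=(a_\delta,b_\delta)$. Then $G:=G_f(a)=G_\phi(b)=((1-\delta)I+a+b)^{-1}$. The elements $u=u_{f,a}$ and $v=u_{\phi,b}$ are bounded and centred, and

$$H+\delta=f_a^{-1}+\phi_b^{-1}-G^{-1}=G^{-1}(I+u)^{-1}(I-uv)(I+v)^{-1}.$$

By freeness, evaluating from the middle outwards, the entrywise trace of $((uv)^k)^*(uv)^k$ is $(D_{\phi,b}D_{f,a})^k(I)$. This decays geometrically by Lemma 2. Therefore

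$$(H+\delta)^{-1}=(I+v)\sum_{k\ge0}(uv)^k(I+u)\,G\qquad\text{in }L^2(\tau).$$

Every term containing $u$ is an alternating product of centred elements and is annihilated by $\mathbb E_\mu$. Thus $\mathbb E_\mu(H+\delta)^{-1}=(I+v)G=\phi_{b_\delta}\preceq\phi$.

Let $\delta\downarrow0$. By monotone convergence, $H$ is injective and $\mathbb E_\mu H^{-1}=\phi_{b_0}$. Hence $\mathcal H^{-1}=S(H^{-1}\oplus\chi_0)S^T$. Truncating to $\{\|S\|\le j\}$ and using monotone convergence again,
$$\mathbb E_\mu\mathcal H^{-1}=S(\phi_{b_0}\oplus\chi_0)S^T\preceq\Phi.$$
Its lower right block is as stated. ∎

With $K$ from Proposition 6 and $\varepsilon>0$, define

$$F=\varepsilon(K^TK+\varepsilon)^{-1},\qquad\hat A=n^{-1/2}\,U\,(F\Xi)_2,$$

where the subscript selects the last $r$ columns. The operator $F$ depends only on $Y$, while $\hat A$ also depends on the hidden variables.

**Proposition 8.** *Assume regularity. Let $n\to\infty$, then $\eta\to0$, then $\varepsilon\to0$. The iterated upper limit of each of the following is zero:*

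1. $n^{-1}\mathbb E\|F\|_F^2$;
2. $\|\mathbb E\hat A^T\hat A-Q\|$ *and* $\|\mathbb E(A-\hat A)^T(A-\hat A)-(\Theta-Q)\|$;
3. $\mathbb E\|\hat\Pi(A-\hat A)\|_F^2$, *for any projections $\hat\Pi$ of rank $o(n)$ depending only on $Y$ and on independent randomness.*

*Proof.* Put $D=(K^TK+\varepsilon)^{-1}K^Tg(M)$. Then $\|D\|\le\varepsilon^{-1/2}$, and Proposition 6 gives

$$\limsup n^{-1}\mathbb E\|(I-F)\mathcal C-D\|_1\le\eta\,\varepsilon^{-1/2}.\tag{7}$$

As $n\to\infty$ and then $\eta\to0$, the uniformly bounded operators $(K,g(M),I-P_0)$ converge in joint $*$-distribution to $(\mathcal H,I,1_{\mathcal B})$. So $F$ converges to $\varepsilon/(\mathcal H^2+\varepsilon)$ and $D$ converges to $\mathcal H/(\mathcal H^2+\varepsilon)$.

By (7), $D(I-F)$ is close in normalized trace norm to the positive operator $(I-F)\mathcal C(I-F)$. Hence $\mathcal H^3/(\mathcal H^2+\varepsilon)^2\succeq0$. Thus $\mathcal H\succeq0$, and Lemma 7 applies. Injectivity of $\mathcal H$ gives claim 1.

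Write $A=\hat A+A^\circ+A^\perp$, with

$$A^\circ=n^{-1/2}U((I-F)\Xi)_2,\qquad A^\perp=(I-UU^T)A.$$

Fix a unit $v\in\mathbb R^r$ and define the contraction $E_v:\Xi\mapsto U\Xi_2v$. Then

$$\mathbb E\langle A^\circ v,Av\rangle=n^{-1}\mathbb E\operatorname{tr}E_v(I-F)\mathcal CE_v^T,$$
$$\mathbb E\|A^\circ v\|^2=n^{-1}\mathbb E\operatorname{tr}E_v(I-F)\mathcal C(I-F)E_v^T.$$

Both $\mathcal H/(\mathcal H^2+\varepsilon)$ and $\mathcal H^3/(\mathcal H^2+\varepsilon)^2$ increase to $\mathcal H^{-1}$ as $\varepsilon\downarrow0$. By (7) and Lemma 7, both expressions therefore tend to $v^T\mathcal Ev$, where

$$\mathcal E=\int_{\mathcal B}\big[\chi-\psi b_0(I+\phi b_0)^{-1}\psi\big]d\mu .$$

By Lemma 4, $A^TUU^TA\to\int_{\mathcal B}\chi\,d\mu+Q_0=\mathcal E+Q$. Expanding $\hat A=UU^TA-A^\circ$ and $A-\hat A=A^\circ+A^\perp$ gives claim 2.

For claim 3, (7) gives

$$\mathbb E\|\hat\Pi A^\circ v\|^2\le\varepsilon^{-1/2}\big(\eta+n^{-1}\mathbb E\operatorname{rank}\hat\Pi\big)+o(1).$$

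If $\gamma<1$ then $A^\perp=0$. If $\gamma>1$, then by (5) the law of $A^\perp$ given $Y$ is invariant under rotations of $\ker Y^T$. Hence $\mathbb E\|\hat\Pi A^\perp v\|^2\le C\,\mathbb E\operatorname{rank}\hat\Pi/(p-n)\to0$. ∎

**Proof of Theorem (i).** For a regular sequence with $\gamma\ne1$, use
$$\|\hat\Pi Av\|\le\|\hat Av\|+\|\hat\Pi(A-\hat A)v\|$$
and Proposition 8.

In general, pass to a subsequence attaining the upper limit. Take $\gamma'<\gamma$ with $\gamma'\ne1$. By Lemma 5 there are arbitrarily small $s<0$ for which the model with $\lceil p/\gamma'\rceil$ observations and noise covariance $\Sigma+sI$ is regular along a further subsequence.

The original data can be simulated from this model by discarding observations and adding independent $N(0,|s|I)$ noise. So the upper limit is at most $v^TQ(\gamma',s)v$. Now apply Lemma 3. ∎

## 5. The adaptive estimator

We return to (A1)–(A3), with no Gaussian assumption and no random rotation. Write $\mathsf Y=Y/\sqrt n$ and $\mathsf X=X/\sqrt n$. The matrices $\mathsf YJ^k\mathsf Y^T$, $k\in\mathbb Z$, are the circular sample autocovariances. A *filter* is a symmetric noncommutative polynomial in them with rational coefficients. Up to centring and end effects, the matrix used in [1] is one such filter.

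**Lemma 9.** *Let $\gamma\ne1$ and $\varepsilon\in(0,1)$. For every subsequence there are a further subsequence and a filter with the following property. The span $W$ of its $\lceil\varepsilon p\rceil$ leading eigenvectors satisfies*
$$\operatorname{tr}(P_W\Pi)\ge\operatorname{tr}(\Theta^{-1}Q)-\varepsilon$$
*with probability tending to one.*

*Proof.* Let $\xi_1,\dots,\xi_{2r}$ be the columns of $\mathsf X$ and $A$. Consider $p\times r$ matrices $\tilde A$ with columns $\sum_j\mathcal P_{ij}\xi_j$, where the $\mathcal P_{ij}$ are fixed polynomials in $\mathsf Y,\mathsf Y^T,J^{\pm1}$ of the appropriate shapes. Put

$$S_1=n^{-1}\sum_{i,j}\|\mathcal P_{ij}\|_F^2,\qquad S_2=\|(A-\tilde A)\Theta^{-1/2}\|_F^2 .$$

Fix $\iota>0$. We first find rational polynomials such that, in the Gaussian model,

$$\limsup\mathbb ES_1<\iota,\qquad\limsup\mathbb ES_2<r-\operatorname{tr}(\Theta^{-1}Q)+\iota.\tag{8}$$

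Both quantities are rotation invariant, so we may use Section 4.

**Step 1: polynomials in perturbed data.** Replace $Y$ by $Y+\sqrt sZ'$, with $Z'$ independent and standard Gaussian. By Lemmas 3 and 5 we can choose a small $s>0$ such that $Q(\gamma,s)$ is close to $Q$ and the perturbed model is regular along a further subsequence. Apply Proposition 8 to it.

The subspace $\{(0,P_0Z'')\,:\,Z''\in\mathbb R^{n\times r}\}$ reduces $K$, since $\Lambda(0)$ is block diagonal. Also $UP_0=0$. So $Z_0$ drops out, and $\hat A=U\big(F(\mathsf X,U^TA)\big)_2$.

When the spectrum of $M$ lies in $\mathbb S$, both $U$ and $F$ are uniform norm limits of fixed polynomials in the perturbed data and $J^{\pm1}$, by the Weierstrass theorem. The complementary event contributes $o(1)$ to expectations. Claims 1 and 2 of Proposition 8 give (8) for polynomials in the perturbed data.

**Step 2: removing the perturbation.** Average these polynomials over $Z'$. By Jensen's inequality, (8) persists.

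In Wick's formula, each contraction contributes a factor $1/n$ and creates at most one trace. So the average is a finite combination of words in $\mathsf Y,\mathsf Y^T,J^{\pm1}$, whose coefficients are polynomials in $1/n$ and in normalized traces of such words. These coefficients converge in probability, by asymptotic freeness, and have bounded moments. Replace them by rational numbers close to their limits. This proves (8).

**Step 3: general distributions.** We show that each $S_i$ equals a deterministic sequence plus $o_P(1)$, and that the sequence depends only on $A$, $\Sigma$ and $\rho$.

Expand $\mathsf Y=A\mathsf X^T+\mathsf E$, with $\mathsf E=\Sigma^{1/2}Z/\sqrt n$, and condition on $X$. Then $S_2$ is a polynomial in forms $h=u^T\mathcal Wu'$, where $u,u'$ are among the $\xi_j$ and $\mathcal W$ is a word in $\mathsf E,\mathsf E^T,J^{\pm1}$. Up to $o_P(1)$, $S_1$ is a combination of normalized traces of such words. These are averages of forms $h$ with coordinate vectors $u=u'$.

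For Gaussian $Z$, the Poincaré inequality gives $\operatorname{Var}h=O(1/n)$. For general $Z$, interpolate by $Z_\vartheta=\sqrt\vartheta Z+\sqrt{1-\vartheta}Z'$ as in [22]. With $\kappa_k$ the cumulants of the entries, every polynomial $h$ satisfies the finite expansion

$$\frac d{d\vartheta}\mathbb Eh(Z_\vartheta)=\sum_{k\ge3}\frac{\kappa_k\vartheta^{k/2-1}}{2(k-1)!}\sum_{i,j}\mathbb E\,\partial_{ij}^kh(Z_\vartheta).$$

Put $\zeta_n=1+\|Z_\vartheta\|/\sqrt n$, which has bounded moments. Each term of $\partial_{ij}^kh$ is at most $Cn^{-k/2}\zeta_n^C$ times a product of two coordinates, each indexed by $i$ or $j$. These are coordinates of vectors that do not depend on $(i,j)$ and have norm at most $C\zeta_n^C$. By Cauchy–Schwarz,
$$\sum_{i,j}|\partial^k_{ij}h|\le Cn^{1-k/2}\zeta_n^{C'}.$$
The Leibniz rule gives the same bound for $h^2$. So the first two moments of $h$ match the Gaussian ones up to $O(n^{-1/2})$. Hence $h$ equals its Gaussian mean up to $o(1)$ in $L^2$, uniformly over bounded $u,u'$.

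It remains to see how these means depend on $X$. The Gaussian mean of a $p\times n$ word is zero by parity. By Wick's formula, the mean of an $n\times n$ word is a combination of boundedly many powers of $J$, with bounded coefficients. So $X$ enters only through finitely many matrices $\mathsf X^TJ^k\mathsf X$. These converge to autocovariances by the ergodic theorem.

Consequently $S_1<\iota$ and $S_2<r-\operatorname{tr}(\Theta^{-1}Q)+\iota$ with probability tending to one, under (A1)–(A3).

**Step 4: the filter.** Take $\mathcal L=\sum_{i,j}\mathcal P_{ij}\mathcal P_{ij}^T$. Every $p\times p$ word is a product of matrices $\mathsf YJ^k\mathsf Y^T$, so $\mathcal L$ is a filter. Since $\operatorname{tr}\mathcal L=nS_1$,

$$\|(I-P_W)\mathcal P_{ij}\|^2\le\frac{\operatorname{tr}\mathcal L}{\varepsilon p}\le\frac{C\iota}\varepsilon .$$

Therefore $\|(I-P_W)A\Theta^{-1/2}\|_F\le S_2^{1/2}+C(\iota/\varepsilon)^{1/2}$. The square of the left side is $r-\operatorname{tr}(P_W\Pi)+o(1)$. Take $\iota$ small. ∎

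The next step reduces $W$ to dimension $r$. It uses a cross-fitted version of the matrix of [1],
$$L=\sum_{k=1}^{k_0}\Gamma_k\Gamma_k^T,\qquad\Gamma_k=A\rho(k)A^T.$$
By (A1) and (A2), $L$ has rank $r$ and $L\succeq c\Pi$ for large $n$.

Take two disjoint blocks of $N$ consecutive observations, with ordinary uncentred sample autocovariances $\hat\Gamma_k$ and $\hat\Gamma_k'$. Let $\hat L$ be the symmetric part of $\sum_{k=1}^{k_0}\hat\Gamma_k\hat\Gamma_k'^T$. The *refinement* of $W$ is the span $V$ of the $r$ leading eigenvectors of the compression of $\hat L$ to $W$.

**Lemma 10.** *Suppose $W$ depends only on observations outside the two blocks, $r\le\dim W\le d$, and $d+\log n\le N$. Then*
$$\operatorname{tr}(P_V\Pi)\ge\operatorname{tr}(P_W\Pi)-C\frac{\sqrt{(d+\log n)\,n}}N-o_P(1).$$

*Proof.* Condition on $x$, and let $\hat\rho_k$ be the sample autocovariance of the factors in the first block. With probability tending to one, $\sum|x_t|^2\le CN$ in each block.

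For fixed unit $u,v$, the quantity $u^T(\hat\Gamma_k-A\hat\rho_kA^T)v$ is a sum of centred linear and quadratic forms in the noise. By the Hoeffding and Hanson–Wright inequalities [23], its absolute value exceeds $t$ with probability at most $Ce^{-cN\min(t,t^2)}$.

Let $W_1,W_2$ have dimension at most $d$ and be independent of the noise in that block. Net arguments give, with probability tending to one,

$$\|P_{W_1}(\hat\Gamma_k-A\hat\rho_kA^T)P_{W_2}\|\le C\sqrt{\frac{d+\log n}N},\qquad\|P_{W_1}\hat\Gamma_k\|\le C\sqrt{\frac nN}.$$

For the second bound, the block's data matrix has norm $O(\sqrt n)$, and norm $O(\sqrt N)$ after projection onto $W_1$. The same bounds hold for the second block.

Apply them to the first block with $W_1=W$ and $W_2=\hat\Gamma_k'^TW$. Then apply them to the second block with $W_1=W$ and $W_2=\operatorname{range}A$. Since $\hat\rho_k\to\rho(k)$ in probability in both blocks,

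$$e:=\|P_W(\hat L-L)P_W\|\le C\sqrt{(d+\log n)n}\,/N+o_P(1).$$

The $(r+1)$-th eigenvalue of the compression, if there is one, is at most $e$. So every unit $u\in W\ominus V$ satisfies $c\|\Pi u\|^2\le u^TLu\le2e$. As $\Pi$ has rank $r$, we get $\operatorname{tr}((P_W-P_V)\Pi)\le2re/c$. ∎

**The estimator $\hat\Pi_*$.** A *candidate* is a triple $(\mathcal L,\zeta,\varepsilon)$, consisting of a filter and two rationals in $(0,1/4)$. It produces an $r$-dimensional subspace in two steps.

1. Evaluate $\mathcal L$ on the first $\lfloor(1-3\zeta)n\rfloor$ observations, and take the span of its $\lceil\varepsilon p\rceil$ leading eigenvectors.
2. Refine this span using the next two blocks of length $\lfloor\zeta n\rfloor$.

Fix an encoding of candidates by binary strings. At sample size $n$, run those whose code has length at most $\log_2\log n$, which can be evaluated in at most $n$ matrix operations, and which satisfy $\zeta n\ge2n^{3/4}$ and $\varepsilon p\ge r$. There are $O(\log n)$ of them, and every fixed candidate is eventually included.

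Form the sum of their output subspaces. Refine it using the last two blocks of length $\lfloor n^{3/4}\rfloor$, which no candidate has used. Let $\hat\Pi_*$ be the projection onto the result, defined arbitrarily for the finitely many $n$ where the construction does not apply. This takes polynomially many matrix products and eigendecompositions.

**Proof of Theorem (ii).** By Lemma 10, the last refinement loses $O(n^{-1/4}\sqrt{\log n})+o_P(1)$. So $\hat\Pi_*$ does as well as any fixed candidate, up to $o_P(1)$.

Fix $\eta>0$. By Lemma 3, choose a small rational $\zeta$ such that $\gamma'=\gamma/(1-3\zeta)\ne1$ and
$$\operatorname{tr}(\Theta^{-1}Q(\gamma',0))>\operatorname{tr}(\Theta^{-1}Q)-\eta.$$
Then choose a rational $\varepsilon<\eta$ so small that Lemma 10 applies with $d=\lceil\varepsilon p\rceil$ and $N=\lfloor\zeta n\rfloor$, and its error $C\sqrt\varepsilon/\zeta$ is below $\eta$.

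Given any subsequence, apply Lemma 9 to the training sample. It supplies a further subsequence and a filter $\mathcal L$. Comparing with the candidate $(\mathcal L,\zeta,\varepsilon)$ gives

$$\mathbb P\Big(\operatorname{tr}(\hat\Pi_*\Pi)\ge\operatorname{tr}(\Theta^{-1}Q)-4\eta\Big)\to1$$

along it. Since the first subsequence was arbitrary, this holds along the whole sequence. ∎

Finally, (A1)–(A3) and $Q$ are unchanged by any sequence of rotations $O$. So in the Gaussian model (ii) holds uniformly in $O$, and it holds in expectation because the loss is bounded. Summing (i) over the columns $v$ of $\Theta^{-1/2}$ gives the matching lower bound. This proves the minimax statement.
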